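# Invariance and resolutivity of p-harmonic Perron solutions without finite energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We work in a complete metric space with a doubling measure supporting a $p$-Poincaré inequality, on any open set whose complement has positive capacity. We prove that the upper and lower Perron solutions of *every* boundary function are invariant under perturbations on sets of capacity zero. We also prove that every bounded quasi-semicontinuous boundary function is resolutive. Neither finite energy nor $p$-parabolicity is assumed. In the opposite direction, for all $p\ne2$ and $n\ge2$ we construct a bounded Borel function on the unit sphere of $\mathbb R^n$ that is not resolutive.

## 1. Introduction

We use the setting and terminology of Hansevi [H]. Thus $1<p<\infty$, and $X$ is a complete metric space with a doubling measure $\mu$ supporting a $p$-Poincaré inequality. The set $\Omega\subset X$ is nonempty and open, with $C_p(X\setminus\Omega)>0$. If $\Omega$ is unbounded, then $\partial\Omega$ and $\overline\Omega$ include the point $\infty$. Boundary limits are taken from within $\Omega$. We write $g_u$ for the minimal $p$-weak upper gradient of $u$, and $D^p(\Omega)$ for the space of functions with $g_u\in L^p(\Omega)$.

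For $f:\partial\Omega\to[-\infty,\infty]$, let $\mathcal U_f$ consist of the ($p$-)superharmonic functions $u$ in $\Omega$ that are bounded below and satisfy $\liminf_{y\to x}u(y)\ge f(x)$ for all $x\in\partial\Omega$. Put $\mathcal L_f=-\mathcal U_{-f}$ and
$$\overline Pf=\inf\mathcal U_f,\qquad \underline Pf=\sup\mathcal L_f .$$
The function $f$ is *resolutive* if these agree and are finite. Their common value is then written $Pf$.

### Previous results

The main theorem of [H] (Theorem 7.5) assumes that $\Omega$ is bounded or $p$-parabolic, that $f$ is $\overline C_p(\,\cdot\,;\Omega)$-quasicontinuous on $\overline\Omega\setminus\{\infty\}$, and that $f|_\Omega\in D^p(\Omega)$. It concludes that $f$ is resolutive and that $Pf$ is the energy minimizer $Hf$. For such $f$, and for continuous $f$, the solution is invariant under perturbations on sets of capacity zero [H, Theorems 7.6 and 7.8]. These results extend those of Björn, Björn and Shanmugalingam [BBS1, BBS2] for bounded sets. The strongest related results known to me are the following.

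- Björn and Björn [BB2, Theorem 1.4] proved that continuous functions are resolutive without assuming parabolicity. Perturbation results for special classes of data on unbounded sets, including Sobolev-type data, are in [BB2, BBL].
- Björn, Björn and Sjödin [BBSj] proved invariance for *Sobolev-resolutive* data, which are defined through superharmonic functions of finite energy. They also studied quasi-semicontinuous data in that framework. Results for characteristic functions go back to Avilés–Manfredi and Kurki; see the history in [BBSj].
- Bounded semicontinuous functions are resolutive on *regular* Euclidean sets [HKM, Proposition 9.31].

To my knowledge, two basic questions have remained open for $p\neq 2$, even in bounded Euclidean domains. The first is the *invariance problem*: does invariance hold without additional assumptions on $f$ (see [BBSj, Section 1])? The second is whether all bounded Borel functions are resolutive, as they are for $p=2$ by Brelot's theorem (see [K, Section 2]). We answer the first positively and the second negatively.

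### New results

Fix a finite measure $d\nu=\rho\,d\mu$ on $\Omega$ with $0<\rho\le1$, and put
$$\mathcal E(\psi)=\int_\Omega|\psi|^p\,d\nu+\int_\Omega g_\psi^p\,d\mu .$$
Call $\psi\in D^p(\Omega)$ *admissible* for $E\subset\overline\Omega$ if $0\le\psi\le1$, $\psi=1$ on $E\cap\Omega$, and $\psi(y)\to1$ as $y\to x$ for each $x\in E\cap\partial\Omega$. Let $\operatorname{Cap}(E)$ be the infimum of $\mathcal E(\psi)$ over all admissible $\psi$.

On subsets of $\overline\Omega\setminus\{\infty\}$ we have $\operatorname{Cap}\le\overline C_p(\,\cdot\,;\Omega)\le C_p$. Our results therefore also hold for these two usual capacities.

If $\Omega$ is $p$-parabolic, then $\operatorname{Cap}(\{\infty\})=0$. Indeed, for each compact $K\subset\Omega$ there is then a function $\eta$ of bounded support with $\chi_K\le\eta\le1$ and arbitrarily small energy, and $1-\eta$ is admissible for a neighbourhood of $\infty$.

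**Theorem A.** *Let $f:\partial\Omega\to[-\infty,\infty]$ be arbitrary, and let $u$ be superharmonic and bounded below in $\Omega$. Suppose that for every $\delta>0$ there is $E\subset\overline\Omega$ with $\operatorname{Cap}(E)<\delta$ such that*
$$\liminf_{\Omega\setminus E\ni y\to x}u(y)\ge f(x)\qquad\text{for all }x\in\partial\Omega\setminus E. \tag{1.1}$$
*Then $\overline Pf\le u$.*

The lower limit in (1.1) is $+\infty$ if $x$ is not a limit point of $\Omega\setminus E$.

**Corollary B.**

1. *If arbitrary functions $f_1,f_2:\partial\Omega\to[-\infty,\infty]$ agree outside a set $E$ with $\operatorname{Cap}(E)=0$, then $\overline Pf_1=\overline Pf_2$ and $\underline Pf_1=\underline Pf_2$.*
2. *Let $u$ and $-v$ be superharmonic and bounded below. If $\limsup_{y\to x}v(y)\le\liminf_{y\to x}u(y)$ for all $x\in\partial\Omega\setminus E$, where $\operatorname{Cap}(E)=0$, then $v\le u$ in $\Omega$.*
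3. *Let $u:\overline\Omega\to\mathbb R$ be bounded, and $p$-harmonic in $\Omega$. If $u|_{\overline\Omega\setminus E}$ is continuous for sets $E$ with arbitrarily small $\operatorname{Cap}(E)$, then $u|_{\partial\Omega}$ is resolutive and its Perron solution is $u$.*

Call $f$ *quasi-lsc* if for every $\delta>0$ there is a relatively open $E\subset\partial\Omega$ with $\operatorname{Cap}(E)<\delta$ such that $f|_{\partial\Omega\setminus E}$ is lower semicontinuous (lsc).

**Theorem C.** *Let $f:\partial\Omega\to(-\infty,\infty]$ be quasi-lsc and bounded below. Then $f$ is resolutive if and only if $\underline Pf<\infty$ in $\Omega$. In particular, every bounded $f$ such that $f$ or $-f$ is quasi-lsc is resolutive.*

Thus all bounded quasicontinuous functions and all bounded semicontinuous functions on $\partial\Omega$ are resolutive. No extension of finite energy, no parabolicity and no boundary regularity is required.

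Theorem A also implies the main theorem of [H], including data that are unbounded in both directions (Remark 4.1). The identity $Pf=Hf$ itself can fail on $p$-hyperbolic sets, as shown in [H].

The last theorem shows that Theorem C does not extend even to differences of semicontinuous functions.

**Theorem D.** *Let $p\ne2$ and $n\ge2$, and let $\Omega$ be the unit ball of unweighted $\mathbb R^n$. There is a function $f$ on $\partial\Omega$, the difference of two bounded lsc functions, with $\underline Pf(0)<\overline Pf(0)$.*

So bounded Borel functions need not be resolutive, and the bounded resolutive functions do not form a vector space.

**Methods.** As in [BBS1, H], we raise a superharmonic function near a small set by solving an obstacle problem. The new point is Lemma 3.1, which controls the change independently of the energy of the function being raised. Its proof uses concave and convex changes of the unknown, a classical device in Caccioppoli estimates and uniqueness proofs (compare [BM]). Theorem D builds on a periodic solution of Wolff [W] and Lewis [L], and on the failure of subadditivity discovered by Llorente, Manfredi and Wu [LMW].

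## 2. Standard facts

Facts (F1)–(F4) can be found in [BB1, Chapters 1, 2, 5 and 7–9]. Below, $G\Subset\Omega$ is open.

**(F1) Calculus.** If $h_1,h_2,h_3\in N^{1,p}(G)$ are bounded and $\Phi$ is $C^1$ near the closure of the range of $h=(h_1,h_2,h_3)$, then
$$g_{\Phi(h)}\le\sum_i|\partial_i\Phi(h)|\,g_{h_i}\quad\text{a.e.}$$
This is the ordinary chain rule along $p$-almost every curve. If $h\in N^{1,p}(G)$ and $0\le h\le h_0$ q.e. for some $h_0\in N^{1,p}_0(G)$, then $h\in N_0^{1,p}(G)$.

For a sequence $\sigma_i\in D^p(\Omega)$ with $0\le\sigma_i\le1$, the function $\sup_i g_{\sigma_i}$ is a $p$-weak upper gradient of $\sup_i\sigma_i$. Hence $\mathcal E(\sup_i\sigma_i)\le\sum_i\mathcal E(\sigma_i)$, and $\operatorname{Cap}$ is countably subadditive.

**(F2) Maz'ya's inequality.** If $B_0$ is a ball with $C_p(\frac12B_0\setminus\Omega)>0$, then
$$\int_{B_0\cap\Omega}|z|^p\,d\mu\le C\int_\Omega g_z^p\,d\mu\qquad\text{for all }z\in N_0^{1,p}(\Omega),$$
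with $C$ independent of $z$.

**(F3) Superharmonic functions.** They are finite a.e. and *lsc-regularized*, that is, $u(x)=\operatorname{ess\,lim\,inf}_{y\to x}u(y)$. Finite minima of superharmonic functions are superharmonic, and so are increasing limits that are finite a.e.

A bounded superharmonic $u$ in $\Omega$ belongs to $N^{1,p}(G)$ and satisfies $\int_Gg_u^p\,d\mu\le\int_Gg_{u+h}^p\,d\mu$ for $0\le h\in N^{1,p}_0(G)$. Its Poisson modification in $G$ is superharmonic in $\Omega$, at most $u$, $p$-harmonic in $G$, and equal to $u$ outside $\overline G$.

**(F4) The obstacle problem.** For $h\in N^{1,p}(G)$ there is a unique lsc-regularized minimizer $R_Gh$ of $\int_Gg_w^p\,d\mu$ among all $w$ with $w-h\in N_0^{1,p}(G)$ and $w\ge h$ q.e. It is superharmonic in $G$. By comparison, $R_Gh\le s$ for every bounded superharmonic $s\in N^{1,p}(G)$ with $s\ge h$ q.e.

**(F5) Perron solutions** [H, Section 6]. We have $\underline Pf\le\overline Pf$. In each component of $\Omega$, each of these is $p$-harmonic or identically $\pm\infty$. In particular, by (F3), if $u$ is superharmonic and $\overline Pf\le u$ a.e., then $\overline Pf\le u$ everywhere.

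**(F6) The Kellogg property.** A point $x\in\partial\Omega$ is *regular* if $\underline P\varphi(y)\to\varphi(x)$ as $y\to x$ for every $\varphi\in C(\partial\Omega)$. The finite irregular points form a set of zero $C_p$-capacity [BH]. Suppose that $\Omega$ is unbounded. If $X$ is $p$-hyperbolic, then $\infty$ is regular [BB2, Theorem 1.3]. Otherwise $\Omega$ is $p$-parabolic and $\operatorname{Cap}(\{\infty\})=0$. So in all cases the set of irregular points is $\operatorname{Cap}$-null.

## 3. Raising a superharmonic function

Put $q=p/(p-1)$.

**Lemma 3.1.** *Let $G\Subset\Omega$ be open and let $0<\varepsilon\le\frac12$. Let $u\ge0$ be bounded and superharmonic in $\Omega$, let $\psi\in N^{1,p}(G)$ satisfy $0\le\psi\le1$, and put $w=R_G(u+\psi)$. Then $u\le w\le u+1$, and there is $z\in N_0^{1,p}(G)$ such that*
$$z\ge\tfrac12\varepsilon^q\quad\text{on }\{w\ge(1+\varepsilon)u+5\varepsilon\}\cap\{\psi\le\varepsilon/2\}$$
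*and*
$$\int_Gg_z^p\,d\mu\le C(p,\varepsilon)\int_Gg_\psi^p\,d\mu .$$

*Proof.* The bounds on $w$ follow from (F3) and (F4). Define
$$\alpha(t)=(1+\varepsilon)t+4\varepsilon-\varepsilon e^{-t},\qquad\beta(t)=t+\varepsilon e^{-t}.$$
For $t\ge0$, both $\alpha'$ and $\beta'$ lie in $[\frac12,2]$, and $-\alpha''=\beta''=\varepsilon e^{-t}$. Put
$$D=\beta(w)-\alpha(u),\qquad\theta=D_+^q,\qquad\theta'=qD_+^{q-1},\qquad\eta=(1-\psi/\varepsilon)_+ .$$
Then
$$w-(1+\varepsilon)u-4\varepsilon\le D\le w-(1+\varepsilon)u-2\varepsilon\le1-\varepsilon u. \tag{3.1}$$
Consequently $0\le\theta\le1$, and
$$u,w\le1+1/\varepsilon\ \text{ where }\theta>0,\qquad w-u-\psi\ge\varepsilon\ \text{ where }\theta\eta>0. \tag{3.2}$$

Consider the bounded nonnegative functions
$$h_1=\alpha'(u)^{p-1}\theta\eta^p,\qquad h_2=\beta'(w)^{p-1}\theta\eta^p,\qquad z=\theta\eta .$$
They are $C^1$ functions of $(u,w,\eta)$. By (3.2), each is at most a constant times $w-u-\psi\in N_0^{1,p}(G)$ q.e. Hence they belong to $N^{1,p}_0(G)$, and for small $t>0$ the function $w-th_2$ is a competitor in the obstacle problem. Therefore
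$$\int_Gg_u^p\,d\mu\le\int_Gg_{u+th_1}^p\,d\mu,\qquad\int_Gg_w^p\,d\mu\le\int_Gg_{w-th_2}^p\,d\mu. \tag{3.3}$$

Write $A=\alpha'(u)g_u$ and $B=\beta'(w)g_w$. For small $t$, the partial derivative of $u+th_1$ with respect to $u$ is positive, and so is that of $w-th_2$ with respect to $w$. Thus (F1) gives $g_{u+th_1}\le g_u+tT_1$ and $g_{w-th_2}\le g_w+tT_2$ a.e., where
$$\begin{aligned}
T_1&=\alpha'(u)^{p-1}\big[\theta'\eta^p(B-A)+p\theta\eta^{p-1}g_\eta\big]+(p-1)\alpha'(u)^{p-2}\alpha''(u)\,\theta\eta^pg_u,\\
T_2&=\beta'(w)^{p-1}\big[\theta'\eta^p(A-B)+p\theta\eta^{p-1}g_\eta\big]-(p-1)\beta'(w)^{p-2}\beta''(w)\,\theta\eta^pg_w .
\end{aligned}$$
Both belong to $L^p(G)$. Insert these bounds in (3.3), differentiate at $t=0^+$, and add. This gives $\int_G(g_u^{p-1}T_1+g_w^{p-1}T_2)\,d\mu\ge0$, that is,
$$\begin{aligned}
&(p-1)\int_G\theta\eta^p\Big(\frac{|\alpha''(u)|}{\alpha'(u)^2}A^p+\frac{\beta''(w)}{\beta'(w)^2}B^p\Big)d\mu
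+\int_G\theta'\eta^p(A^{p-1}-B^{p-1})(A-B)\,d\mu\\
&\qquad\le p\int_G\theta\eta^{p-1}(A^{p-1}+B^{p-1})\,g_\eta\,d\mu .
\end{aligned}$$
The second integral is nonnegative. By (3.2), the two quotients in the first integral are bounded below on $\{\theta>0\}$ by a positive constant depending only on $\varepsilon$. All the integrals are finite, so Young's inequality gives
$$\int_G\theta\eta^p(A^p+B^p)\,d\mu\le C(p,\varepsilon)\int_Gg_\eta^p\,d\mu. \tag{3.4}$$

Finally, $g_z\le\theta'\eta(A+B)+\theta g_\eta$, while $(\theta')^p=q^p\theta$ and $g_\eta\le g_\psi/\varepsilon$. The energy bound for $z$ therefore follows from (3.4). The lower bound for $z$ follows from (3.1). ∎

**Lemma 3.2.** *For each $\varepsilon>0$ there is $\delta(\varepsilon)>0$ with the following property. Let $u\ge1$ be any superharmonic function in $\Omega$, and let $\psi\in D^p(\Omega)$ satisfy $0\le\psi\le1$ and $\mathcal E(\psi)<\delta(\varepsilon)$. Then there is a superharmonic $v$ in $\Omega$ with*
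$$u\le v\le u+1,\qquad v\ge u+\psi\ \text{ a.e.},\qquad\nu(\{v>(1+\varepsilon)u\})\le\varepsilon .$$

*Proof.* It suffices to take $\varepsilon\le\frac12$ and prove the conclusion with $6\varepsilon$ in place of $\varepsilon$. Choose a ball $B_0$ as in (F2), so large that $\nu(\Omega\setminus B_0)<\varepsilon$. Exhaust $\Omega$ by open sets $G_1\Subset G_2\Subset\cdots$, and put $u_k=\min\{u,k\}$ and $w_k=R_{G_k}(u_k+\psi)$.

By (F4), $w_k\le w_{k+1}$ in $G_k$. The limit $v=\lim w_k$ satisfies $u\le v\le u+1$, and $v\ge u+\psi$ a.e. By (F3) it is superharmonic in each $G_k$, and hence in $\Omega$.

Let $z_k$ be given by Lemma 3.1 for $u_k$ and $G_k$. Since $(1+6\varepsilon)u\ge(1+\varepsilon)u_k+5\varepsilon$, Chebyshev's inequality and (F2) give
$$\begin{aligned}
\nu(G_k\cap\{w_k>(1+6\varepsilon)u\})&\le\nu(\Omega\setminus B_0)+\nu(\{\psi>\varepsilon/2\})+\mu(B_0\cap\{z_k\ge\varepsilon^q/2\})\\
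&\le\varepsilon+C\mathcal E(\psi).
\end{aligned}$$
Here $C$ is independent of $u$, $\psi$ and $k$. The sets on the left increase to $\{v>(1+6\varepsilon)u\}$, so $\delta=\varepsilon/C$ works. ∎

**Proposition 3.3.** *For each $0<\varepsilon<1$ there are positive numbers $\delta_1,\delta_2,\dots$ with the following property. Let $E_i\subset\overline\Omega$ satisfy $\operatorname{Cap}(E_i)<\delta_i$, and let $u\ge1$ be superharmonic. Then there are a function $\Psi:\Omega\to[0,\infty]$ and a superharmonic $v\ge u$ such that:*

- **(a)** *$\Psi\ge i$ on $E_i\cap\Omega$, and $\liminf_{y\to x}\Psi(y)\ge i$ for $x\in E_i\cap\partial\Omega$;*
- **(b)** *$\liminf_{y\to x}v(y)\ge\liminf_{y\to x}(u+\Psi)(y)$ for every $x\in\partial\Omega$;*
- **(c)** *$\nu(\{v>(1+\varepsilon)(u+j)\})\le2^{-j}\varepsilon$ for $j=0,1,2,\dots$*

*Proof.* Put $\varepsilon_j=2^{-j-1}\varepsilon$ for $j\ge1$, so that $\prod_j(1+\varepsilon_j)\le1+\varepsilon$. Choose $\delta_i>0$ with $\sum_{i\ge j}\delta_i<\delta(\varepsilon_j)$ for every $j$. Take $\sigma_i$ admissible for $E_i$ with $\mathcal E(\sigma_i)<\delta_i$, and set
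$$\psi_j=\sup_{i\ge j}\sigma_i,\qquad\Psi=\sum_{j\ge1}\psi_j .$$
Then $\Psi\ge i\sigma_i$, which gives (a). Also $\mathcal E(\psi_j)<\delta(\varepsilon_j)$ by (F1).

Let $v_0=u$, and obtain $v_j$ by applying Lemma 3.2 to $v_{j-1}$, $\psi_j$ and $\varepsilon_j$. The increasing limit $v=\lim v_j$ satisfies $v\ge u+\Psi$ a.e. Outside the set $\bigcup_{i>j}\{v_i>(1+\varepsilon_i)v_{i-1}\}$ we have
$$v\le(1+\varepsilon)v_j\le(1+\varepsilon)(u+j).$$
This proves (c). In particular $v$ is finite a.e., and so it is superharmonic. If $u+\Psi\ge t$ on an open set, then $v\ge t$ everywhere on that set, because $v$ is lsc-regularized. This proves (b). ∎

## 4. Invariance and resolutivity

**Proof of Theorem A.** Adding a constant to $u$ and $f$, assume that $u\ge1$. Fix $0<\varepsilon<1$, choose sets $E_i$ satisfying (1.1) with $\operatorname{Cap}(E_i)<\delta_i$, and apply Proposition 3.3.

Let $x\in\partial\Omega$ and $i\ge1$. If $x\in E_i$, then $\liminf_{y\to x}(u+\Psi)(y)\ge i$. If $x\notin E_i$, we use $\Psi\ge i$ on $E_i\cap\Omega$ and (1.1) on $\Omega\setminus E_i$. In both cases
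$$\liminf_{y\to x}(u+\Psi)(y)\ge\min\{f(x),i\}.$$
Letting $i\to\infty$ and using (b), we get $v\in\mathcal U_f$. By (c) with $j=0$,
$$\nu(\{\overline Pf>(1+\varepsilon)u\})\le\varepsilon .$$
Letting $\varepsilon\to0$ gives $\overline Pf\le u$ a.e., and hence everywhere by (F5). ∎

**Proof of Corollary B.** (1) Theorem A gives $\overline Pf_1\le u$ for each $u\in\mathcal U_{f_2}$, so $\overline Pf_1\le\overline Pf_2$. Interchanging $f_1$ and $f_2$ gives equality. For the lower solutions, change signs.

(2) Put $f(x)=\limsup_{y\to x}v(y)$. Then $v\le\underline Pf\le\overline Pf\le u$, the last step by Theorem A.

(3) With $f=u|_{\partial\Omega}$, Theorem A applied to $u$ and to $-u$ gives $\overline Pf\le u\le\underline Pf$. ∎

**Remark 4.1.** Let $\Omega$ and $f$ be as in [H, Theorem 7.5], and put $f_k=\max\{f,-k\}$. The function $Hf_k$ is bounded below. With boundary values $f_k$ it is $\overline C_p(\,\cdot\,;\Omega)$-quasicontinuous on $\overline\Omega\setminus\{\infty\}$, by [H, Proposition 7.4]. The point $\infty$, if present, is $\operatorname{Cap}$-null. Theorem A therefore gives $\overline Pf\le\overline Pf_k\le Hf_k$, and $Hf_k\to Hf$ by [H, Proposition 5.3]. Applying the same argument to $-f$ recovers $Pf=Hf$.

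For Theorem C we need a stability estimate that is uniform in the data.

**Lemma 4.2.** *Let $\varepsilon$ and $\delta_i$ be as in Proposition 3.3. Let $E_i\subset\partial\Omega$ satisfy $\operatorname{Cap}(E_i)<\delta_i$, and put $\Lambda=\sup_i i\chi_{E_i}$. Then every bounded $f\ge1$ on $\partial\Omega$ satisfies*
$$\nu(\{\overline P(f+\Lambda)>(1+\varepsilon)(\overline Pf+j)\})\le2^{-j}\varepsilon,\qquad j=0,1,\dots$$

*Proof.* We first find $u_l\in\mathcal U_f$ converging pointwise to $\overline Pf$. Given $x\in\Omega$ and $t>0$, truncation and Poisson modification give $u\in\mathcal U_f$ that is continuous near $x$ and satisfies $u(x)<\overline Pf(x)+t$. Then $u<\overline Pf+t$ near $x$. A finite minimum of such functions achieves this on any given compact subset of $\Omega$, and the sequence is obtained by exhaustion.

Since $u_l\ge\overline Pf\ge1$, Proposition 3.3 applies to $u_l$. By (a) and (b), the resulting $v$ lies in $\mathcal U_{f+\Lambda}$. By (c), the asserted estimate holds with $u_l$ in place of $\overline Pf$. Let $l\to\infty$ and use Fatou's lemma. ∎

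**Proof of Theorem C.** The condition $\underline Pf<\infty$ is clearly necessary. We prove sufficiency in three steps.

*Step 1: lsc data.* Let $F:\partial\Omega\to[1,\infty]$ be lsc, and put $U_F=\lim_k\underline P\min\{F,k\}$. We claim that
$$\overline PF\le U_F\quad\text{if $U_F$ is finite a.e.} \tag{4.1}$$
Indeed, $U_F\ge1$ is then superharmonic, and $U_F\ge\underline P\varphi$ for each continuous $\varphi\le F$. Since $F$ is the supremum of these $\varphi$, we have $\liminf_{y\to x}U_F(y)\ge F(x)$ at every regular point $x$. Now (4.1) follows from (F6) and Theorem A. In particular, bounded lsc functions are resolutive.

*Step 2: bounded quasi-lsc data.* We may assume that $1\le f\le2$. Given $0<\varepsilon<1$, choose a relatively open $E_1\subset\partial\Omega$ with $\operatorname{Cap}(E_1)<\delta_1$ such that $f|_{\partial\Omega\setminus E_1}$ is lsc. Let $F=2$ on $E_1$ and $F=f$ elsewhere. Then $F$ is lsc, $f\le F$, and $3-f\le3-F+\chi_{E_1}$.

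Apply Lemma 4.2 to $3-F$, with $E_i=\varnothing$ for $i\ge2$. Outside a set of $\nu$-measure at most $\varepsilon$ we obtain
$$3-\underline Pf\le(1+\varepsilon)(3-PF)\le3-PF+2\varepsilon,$$
and hence $\overline Pf\le PF\le\underline Pf+2\varepsilon$. Letting $\varepsilon\to0$ gives $\overline Pf=\underline Pf$ a.e., and thus everywhere by continuity.

*Step 3: the general case.* Assume that $f\ge1$ and $\underline Pf<\infty$. Given $0<\varepsilon<1$, choose relatively open sets $E_i\subset\partial\Omega$ with $\operatorname{Cap}(E_i)<\delta_i$ such that $f|_{\partial\Omega\setminus E_i}$ is lsc. The function $\Lambda=\sup_ii\chi_{E_i}$ is lsc.

The function $F=f+\Lambda$ is also lsc. At points where $\Lambda=\infty$ this follows from $F\ge\Lambda$. Any other point $x$ lies outside $E_i$ for all large $i$. Since $F\ge i$ on $E_i$, the lower limit of $F$ at $x$ is at least $\min\{F(x),i\}$ for all these $i$.

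We have $\min\{F,k\}\le\min\{f,k\}+\Lambda$, and $\overline P\min\{f,k\}\le\underline Pf$ by Step 2. Apply Lemma 4.2 to $\min\{f,k\}$ and let $k\to\infty$. This gives
$$\nu(\{U_F>(1+\varepsilon)(\underline Pf+j)\})\le2^{-j}\varepsilon,\qquad j=0,1,\dots$$
Hence $U_F$ is finite a.e., and $\overline Pf\le\overline PF\le U_F$ by (4.1). Taking $j=0$ and letting $\varepsilon\to0$, we get $\overline Pf\le\underline Pf$ a.e. By (F5), equality holds everywhere. ∎

## 5. A nonresolutive Borel function

From now on $p\ne2$, $n\ge2$, $S$ is the unit sphere of $\mathbb R^n$, and $\mathbb T=\mathbb R/\mathbb Z$. For $g\in C(S)$ let $I(g)=Pg(0)$, with the Perron solution taken in the unit ball. The functional $I$ satisfies
$$g\le g'\ \Rightarrow\ I(g)\le I(g'),\qquad I(sg+t)=sI(g)+t\quad(s,t\in\mathbb R). \tag{5.1}$$
By the strong minimum principle, $I(g)>0$ if $0\le g\not\equiv0$.

We use the basic Euclidean theory in [HKM], the interior gradient estimate for $p$-harmonic functions [T], and the following result.

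**Wolff–Lewis lemma** ([W, Lemma 1] for $p>2$, [L] for $p<2$; see also [ALV, Section 1]). *There is a bounded Lipschitz function $\Phi(s,t)$ on the closed upper half-plane, $p$-harmonic for $t>0$ and $1$-periodic in $s$, such that $\Phi(s,t)\to0$ as $t\to\infty$ but $\int_0^1\Phi(s,0)\,ds\ne0$.*

### 5.1. Rapidly oscillating data

We begin with a barrier. Let $D$ be a ball or a half-space, let $y^0$ be a finite boundary point, and let $z$ be the point at distance $1$ from $y^0$ along the outer normal. Let $\varrho(|y-z|)$ be a radial $p$-harmonic function with $\varrho$ strictly increasing and $\varrho(1)=0$. By convexity,
$$\varrho\big(\sqrt{1+|y-y^0|^2}\,\big)\le\varrho(|y-z|)\le\varrho(1+|y-y^0|)\qquad\text{for }y\in D.$$
Suppose that $g$ is bounded on $\partial D$ and uniformly continuous on its finite part. Comparison with $g(y^0)\pm(\varepsilon+C_\varepsilon\varrho(|y-z|))$ shows that both Perron solutions attain $g$ at all finite boundary points. The rate depends only on $n$, $p$, and the bound and modulus of continuity of $g$. In particular it does not depend on $D$.

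**Lemma 5.1.** *For each $\varphi\in C(\mathbb T)$ there is exactly one bounded continuous function $V_\varphi$ on $\{y_n\ge0\}$ that is $p$-harmonic in $\{y_n>0\}$ and equals $\varphi(y_1)$ on $\{y_n=0\}$. There is a number $m(\varphi)$ with*
$$|V_\varphi(y)-m(\varphi)|\le C(n,p)\|\varphi\|_\infty/y_n .$$
*The functional $m$ is translation invariant and has the properties (5.1). Moreover, $m(\varphi)>0$ if $0\le\varphi\not\equiv0$.*

*Proof.* We first prove a comparison principle. Let $V$ and $V'$ be bounded $p$-harmonic functions in the half-space, continuous up to $\{y_n=0\}$ and $1$-periodic in $y_1,\dots,y_{n-1}$. Suppose that $V\le V'$ on $\{y_n=0\}$.

Let $\eta_R(y_n)$ be $1$ on $[0,R]$, zero on $[2R,\infty)$, and linear in between. Test both equations on $\mathbb T^{n-1}\times(0,\infty)$ with the compactly supported function $(V-V'-\varepsilon)_+\eta_R$. Since $|\nabla V|+|\nabla V'|\le C/y_n$, we obtain
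$$\int_{\{V>V'+\varepsilon,\ y_n<R\}}\big(|\nabla V|^{p-2}\nabla V-|\nabla V'|^{p-2}\nabla V'\big)\cdot(\nabla V-\nabla V')\,dy\le CR^{1-p}.$$
Letting $R\to\infty$ shows that $(V-V'-\varepsilon)_+$ has zero gradient, and so it vanishes. Thus $V\le V'$.

Now let $M\ge\|\varphi\|_\infty$. Let $V^+$ be the upper Perron solution with data $\varphi(y_1)$ and value $M$ at $\infty$. Let $V^-$ be the lower Perron solution with the same data but value $-M$ at $\infty$. Both are bounded by $M$, attain $\varphi(y_1)$, are $1$-periodic in $y_1$, and are independent of $y_2,\dots,y_{n-1}$. Hence $V^+=V^-$. Any solution bounded by $M$ lies between them. Since $M$ may be arbitrarily large, this proves existence and uniqueness.

By periodicity and the gradient estimate, the oscillation of $V_\varphi$ on $\{y_n=t\}$ is at most $C\|\varphi\|_\infty/t$. By comparison with constants, its values on $\{y_n\ge t\}$ lie between its extreme values on $\{y_n=t\}$. This gives $m(\varphi)$ and the estimate. If $0\le\varphi\not\equiv0$, it also gives $m(\varphi)\ge\min_{\{y_n=1\}}V_\varphi>0$. The remaining properties follow from comparison and uniqueness. ∎

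By (5.1), $m$ is $1$-Lipschitz in the supremum norm. For $h\in C(\mathbb T^J)$ we can therefore define $m(h)$ by applying $m$ successively in the variables $s_J,s_{J-1},\dots,s_1$. The properties (5.1) persist.

**Lemma 5.2.** *Let finitely many functions $\Psi\in C(S\times\mathbb T^J)$ be given, each independent of $s\in\mathbb T^J$ when $|x_1|\ge\frac12$. For every $\varepsilon>0$ there is $N\in\mathbb N^J$ such that all of them satisfy*
$$\big|I\big(x\mapsto\Psi(x,x_1N)\big)-I\big(x\mapsto m(\Psi(x,\cdot))\big)\big|<\varepsilon .$$

*Proof.* First let $J=1$. We show that the difference tends to zero as $N\to\infty$. Put $\bar\Psi(x)=m(\Psi(x,\cdot))$, and let $u_N$ be the solution in the ball with data $\Psi(x,Nx_1)$. We claim that for each $R>0$,
$$\limsup_{N\to\infty}\ \max_{x\in S}\big|u_N((1-R/N)x)-\bar\Psi(x)\big|\le C(n,p)\|\Psi\|_\infty/R. \tag{5.2}$$

Take maximum points $x^N$ along a subsequence realizing the upper limit, and orthogonal maps $Q_N$ with $Q_Ne_n=-x^N$. Passing to a further subsequence, assume that $x^N\to x$, $Q_N\to Q$, and $Nx_1^N\to s_0$ in $\mathbb T$. The functions
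$$V_N(y)=u_N(x^N+Q_Ny/N)$$
are $p$-harmonic in the balls $B(Ne_n,N)$, which exhaust $\{y_n>0\}$. Their boundary values
$$\Psi\big(x^N+Q_Ny/N,\ Nx_1^N+(Q_Ny)_1\big)$$
are uniformly bounded and have a common modulus of continuity.

By interior compactness, a subsequence of $V_N$ converges locally uniformly to a bounded $p$-harmonic function $V$ in the half-space. By the barrier estimate, $V$ continuously attains the values $\Psi(x,s_0+\xi\cdot y)$ on $\{y_n=0\}$. Here $\xi$ is the projection of $Q^{T}e_1$ onto that hyperplane, so $|\xi|^2=1-x_1^2$.

If $|x_1|\ge\frac12$, these values are constant, and $V\equiv\bar\Psi(x)$ by uniqueness. Otherwise $|\xi|>\frac12$, and Lemma 5.1, after an orthogonal change of variables and a dilation, gives $|V(Re_n)-\bar\Psi(x)|\le C\|\Psi\|_\infty/R$. Since $V_N(Re_n)=u_N((1-R/N)x^N)$, this proves (5.2).

The function $P\bar\Psi$ is uniformly continuous in the ball, with boundary values $\bar\Psi$. Comparison in $B(0,1-R/N)$ and (5.2) therefore give
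$$\limsup_{N\to\infty}|u_N(0)-I(\bar\Psi)|\le C\|\Psi\|_\infty/R .$$
Let $R\to\infty$.

For $J>1$, use induction to choose $N_1,\dots,N_{J-1}$, with error $\varepsilon/2$, for the functions obtained by applying $m$ in the variable $s_J$. Then choose $N_J$ large and apply the case $J=1$ to the functions $(x,s_J)\mapsto\Psi(x,N_1x_1,\dots,N_{J-1}x_1,s_J)$. ∎

### 5.2. Three periodic functions

The next lemma is the only place where $p\ne2$ is used. The use of translates of the Wolff–Lewis function follows [LMW].

**Lemma 5.3.** *There is $\tau\in(0,1)$ with the following property. For every $\varepsilon>0$ there are $J$ and continuous functions $a,b,w:\mathbb T^J\to[0,1]$ such that $a+w\le1$, $\operatorname{supp}b\cap\operatorname{supp}w=\varnothing$, and*
$$m(a)\le\varepsilon,\qquad m(a+\tau w)\ge\tau-\varepsilon,\qquad m(a+b)\ge\tau .$$

*Proof.* By the Wolff–Lewis lemma and the uniqueness in Lemma 5.1, one of the functions $\varphi=\pm\Phi(\cdot,0)$ has $m(\varphi)=0$ and $\int_0^1\varphi\,ds>0$. Riemann sums of $\varphi$ converge uniformly, so there is $\kappa$ with $\sum_{k=1}^\kappa\varphi(s+k/\kappa)>0$ for all $s$. For small $t>0$, the functions $\varphi_k=1+t\varphi(\cdot+k/\kappa)$ are therefore positive and satisfy
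$$m(\varphi_k)=1,\qquad\prod_{k=1}^\kappa\varphi_k\ge\lambda^\kappa\quad\text{for some }\lambda>1 .$$
On $\mathbb T^J$ define
$$Z_k^J(s)=\min\Big\{1,\ \lambda^{-J}\prod_{j=1}^J\varphi_k(s_j)\Big\},\qquad M_k^J=\max_{i\le k}Z_i^J .$$
By homogeneity, $m(Z_k^J)\le\lambda^{-J}$. The product over $k$ of the untruncated expressions is at least $1$, so $M_\kappa^J\equiv1$.

Let $k$ be the least index for which
$$3\tau:=\limsup_{J\to\infty}m(M_k^J)>0 .$$
Then $k\ge2$. Given $\varepsilon$, we can choose $J$ so that $Y=M^J_{k-1}$ and $Z=Z^J_k$ satisfy
$$m(Y)\le\varepsilon\tau,\qquad m(Z)\le\varepsilon/3,\qquad m(\max\{Y,Z\})\ge2\tau .$$
Put
$$a=\min\{1,Y/\tau\},\qquad w=(1-a-3Z/\tau)_+,\qquad b=\min\{1,(3Z/\tau-2)_+\}.$$
Clearly $a+w\le1$ and $m(a)\le\varepsilon$. The supports of $w$ and $b$ lie in $\{Z\le\tau/3\}$ and $\{Z\ge2\tau/3\}$, respectively. Next, $a+\tau w\ge\tau(a+w)\ge\tau-3Z$, so $m(a+\tau w)\ge\tau-\varepsilon$. Finally, $a+b\ge1$ wherever $\max\{Y,Z\}\ge\tau$. Hence $a+b\ge\max\{Y,Z\}-\tau$ everywhere, and $m(a+b)\ge\tau$. ∎

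### 5.3. Proof of Theorem D

Let $\gamma(s)=L\sin2\pi s$. Translation by $\frac12$ changes the sign of $\gamma$, so $m(\gamma)=0$. Since $m((\sin2\pi s)_+)>0$, we can fix $L$ so large that
$$m(\max\{\gamma,-2\})\ge m(\gamma_+)-2\ge1. \tag{5.3}$$

The function $f$ will contain rapidly oscillating copies of $\gamma$, accumulating on a compact set $W$ where $f\ge0$. They contribute almost nothing to $\underline Pf$. A member of $\mathcal U_f$, however, has boundary values greater than $-1$ near $W$. It therefore cannot follow the negative oscillations there, and (5.3) forces it to be larger.

**Construction.** Open sets and closures are now taken relative to $S$. Let $O_0=\{x\in S:|x_1|<\frac12\}$, and choose a continuous $\omega_0:S\to[0,1]$ with $\omega_0\not\equiv0$ and $\operatorname{supp}\omega_0\subset O_0$. Put
$$F_0=\Gamma_0=0,\qquad d=\tau I(\omega_0)>0,\qquad\varepsilon_k=2^{-k}d/9 .$$
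We construct decreasing open sets $O_k$ and continuous functions $F_k,\omega_k,\Gamma_k$ with
$$F_k,\omega_k\ge0,\qquad F_k+\omega_k\le1,\qquad\operatorname{supp}\omega_k\subset O_k,$$
together with auxiliary continuous functions $r_k$. We write $f_k=F_k+\Gamma_k$. Stage $k\ge1$ has two steps.

*First step.* Take $a,b,w$ from Lemma 5.3 for $\varepsilon_k$. Apply Lemma 5.2, with error $\varepsilon_k$, to the three functions $f_{k-1}(x)+\omega_{k-1}(x)h(s)$, where $h$ is $a$, $a+\tau w$ or $a+b$. With the resulting $N$, put
$$F_k=F_{k-1}+\omega_{k-1}\,a(x_1N),\qquad\omega_k=\omega_{k-1}\,w(x_1N),\qquad b_k=\omega_{k-1}\,b(x_1N).$$
Then $F_k+\omega_k\le F_{k-1}+\omega_{k-1}\le1$, and
$$\begin{aligned}
I(F_k+\Gamma_{k-1})&\le I(f_{k-1})+2\varepsilon_k,\\
I(F_k+\Gamma_{k-1}+\tau\omega_k)&\ge I(f_{k-1}+\tau\omega_{k-1})-2\varepsilon_k,\\
I(F_k+\Gamma_{k-1}+b_k)&\ge I(f_{k-1}+\tau\omega_{k-1})-\varepsilon_k .
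\end{aligned} \tag{5.4}$$

*Second step.* The supports of $\omega_k$ and $b_k$ are disjoint compact subsets of $O_{k-1}$. Choose an open set $O_k$ and a continuous $\zeta_k:S\to[0,1]$ such that
$$\operatorname{supp}\omega_k\subset O_k\subset\overline{O_k}\subset O_{k-1},\qquad\operatorname{supp}\zeta_k\subset O_{k-1}\setminus\overline{O_k},\qquad\zeta_k=1\text{ on }\operatorname{supp}b_k .$$
For each $x$ we have $m(\zeta_k(x)\gamma)=0$. Together with (5.3), this gives $m(\max\{\zeta_k(x)\gamma,-2\})\ge b_k(x)$.

Apply Lemma 5.2, with $J=1$ and error $\varepsilon_k$, to the following functions:

- $F_k+\Gamma_{k-1}+\zeta_k\gamma(s)$;
- $F_k+\Gamma_{k-1}+\tau\omega_k+\zeta_k\gamma(s)$;
- $F_k+\Gamma_{k-1}+\max\{\zeta_k\gamma(s),-2\}$;
- $F_i+r_i+\Gamma_{k-1}+\zeta_k\gamma(s)$, for $1\le i<k$.

With the resulting integer $N'$, put
$$\gamma_k=\zeta_k\,\gamma(N'x_1),\qquad\Gamma_k=\Gamma_{k-1}+\gamma_k,\qquad r_k=\max\{\gamma_k,-2\}-\gamma_k .$$
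Using (5.4), we obtain
$$\begin{aligned}
I(f_k)&\le I(f_{k-1})+3\varepsilon_k,\\
I(f_k+\tau\omega_k)&\ge I(f_{k-1}+\tau\omega_{k-1})-3\varepsilon_k,\\
I(F_k+r_k+\Gamma_k)&\ge I(f_{k-1}+\tau\omega_{k-1})-3\varepsilon_k,\\
I(F_i+r_i+\Gamma_k)&\ge I(F_i+r_i+\Gamma_{k-1})-\varepsilon_k\qquad(1\le i<k).
\end{aligned}$$
This completes stage $k$. Since $I(f_0)=0$, $I(f_0+\tau\omega_0)=d$ and $3\sum_{k\ge1}\varepsilon_k=d/3$, it follows that
$$I(f_k)\le d/3,\qquad I(F_i+r_i+\Gamma_k)\ge2d/3\qquad(1\le i\le k). \tag{5.5}$$

**The function.** The functions $F_k$ increase to an lsc function $F$ with $0\le F\le1$. The functions $\gamma_k$ have disjoint supports and satisfy $|\gamma_k|\le L$. Hence
$$f:=F+\sum_k\gamma_k=\Big(F+\sum_k(\gamma_k)_+\Big)-\sum_k(\gamma_k)_-$$
is a difference of two bounded lsc functions. Let $W=\bigcap_k\overline{O_k}$. By construction,
$$f=f_k\text{ on }S\setminus O_k,\qquad\Gamma_k=0\text{ on }O_k,\qquad f=F\text{ on }W. \tag{5.6}$$
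By compactness, every open set containing $W$ contains $O_k$ for all large $k$.

**The lower solution.** Let $v\in\mathcal L_f$ and $\varepsilon>0$. The function $h(x)=\limsup_{y\to x}v(y)$ is upper semicontinuous on $S$, and $h\le f$. The open sets $\{h<F_i+\varepsilon\}$ increase with $i$ and cover $W$. One of them therefore contains $W$, and hence contains $O_k$ for some $k\ge i$.

By (5.6), we have $h<F_k+\varepsilon=f_k+\varepsilon$ on $O_k$, and $h\le f_k$ outside $O_k$. Thus $v\in\mathcal L_{f_k+\varepsilon}$, and $v(0)\le I(f_k)+\varepsilon$. By (5.5),
$$\underline Pf(0)\le d/3 .$$

**The upper solution.** Let $u\in\mathcal U_f$ and $\varepsilon>0$. The function $g(x)=\liminf_{y\to x}u(y)$ is lsc on $S$, and $g\ge f$. In particular $g\ge F\ge0$ on $W$. Choose $i\ge1$ with $g>-1$ on $O_{i-1}$, and then $k\ge i$ with $g>F_i-\varepsilon$ on $O_k$. We claim that
$$g\ge F_i+r_i+\Gamma_k-\varepsilon\qquad\text{on }S .$$
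There are three cases.

- On $O_k$ we have $r_i=\Gamma_k=0$, so the claim holds by the choice of $k$.
- A point where $r_i>0$ lies in $\operatorname{supp}\zeta_i\subset O_{i-1}$, and there $\Gamma_k=\gamma_i$. Hence $F_i+r_i+\Gamma_k=F_i-2\le-1<g$.
- At every other point, $r_i=0$ and $g\ge f=F_k+\Gamma_k\ge F_i+\Gamma_k$.

The claim gives $u(0)\ge I(F_i+r_i+\Gamma_k)-\varepsilon$. By (5.5),
$$\overline Pf(0)\ge2d/3>d/3\ge\underline Pf(0).$$
This proves Theorem D. ∎
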